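\documentclass[11pt]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Gal}{Gal}

\title{Large sets without polynomial progressions in finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for almost every prime $p$ there is a subset of $F_p$ of size $p^{1/2+c}$ with no quadratic progression $(x,x+y,x+y^2)$, $y\neq0$. This improves the greedy bound by a power of $p$. In extension fields we give, for every $k$, a progression defined by $k$ distinct monomials which is avoided by a set of size $q^{1-1/(2k)}$, where a random construction gives $q^{1-1/k}$. For three-term progressions the exponent is $3/4$, compared with the exponent $2/3$ in Lewko's construction for the quadratic progression. We also show that the expected count of quadratic progressions fails for sets of size $q^{3/4}$. We do not improve Lewko's upper bound of $5/6$.
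\end{abstract}

\maketitle

\section{Introduction}
Throughout, $F_q$ is the field with $q$ elements, and its characteristic $p$ is odd. A progression $(x,x+P_1(y),\dots,x+P_k(y))$ is called nontrivial if $y\neq0$. Our first result concerns prime fields.

\begin{theorem}\label{thm:prime}
There is an absolute constant $c>0$ such that, for all but $O(N^{1-c})$ of the primes $p\leq N$, there is a set $A\subset F_p$ with $|A|\geq p^{\frac12+c}$ which contains no nontrivial progression $(x,x+y,x+y^2)$.
\end{theorem}

Bourgain and Chang \cite{BC} proved that a subset of $F_p$ without such progressions has size $O(p^{\frac{14}{15}})$. The exponent was lowered to $\frac{11}{12}$ by Dong, Li and Sawin \cite{DLS}, to $\frac78$ by Kavrut and Wu \cite{KW}, and to $\frac56$ by Lewko \cite{L}, whose theorem holds in every $F_q$. In the other direction, a greedy argument gives sets whose size is of order $q^{\frac12}$. To our knowledge, no larger exponent was known in prime fields. When $q$ is a cube, Lewko constructed sets of size $q^{\frac23}$, and he proposed $\frac23$ as a natural barrier. Lower bounds for the integer problem were obtained by Younis \cite{Y}.

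More generally, let $P_1,\dots,P_k\in\mathbb Z[y]$ be linearly independent and vanish at $0$. Peluse \cite{P1,P2} showed that, in large characteristic, sets of size $q^{1-\gamma}$ contain a nontrivial progression, for some $\gamma>0$ depending on the polynomials. Random selection followed by deletion shows that $\gamma\leq\frac1k$. We halve this bound for suitable monomials.

\begin{theorem}\label{thm:monomial}
Let $k\geq1$ and $q=r^{2k}$, where $r\equiv1\pmod 4$ is a power of a prime $p>2k$. There is an additive subgroup of $F_q$ of size $q^{1-\frac1{2k}}$ which contains no nontrivial progression
$$
(x,\ x+y^{2k},\ x+y^{3\cdot 2k},\ \dots,\ x+y^{(2k-1)\cdot2k}).
$$
In particular, for $k=2$, a set of size $q^{\frac34}$ avoids $(x,x+y^4,x+y^{12})$.
\end{theorem}

For $p>4k^2$, this is the largest possible size of such a subgroup up to a factor of $4$; see Section \ref{sec:upper}. A related construction applies to consecutive powers.

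\begin{theorem}\label{thm:consecutive}
Let $k\geq2$, let $m$ be the largest odd divisor of $k$, and let $p>k$. Consider progressions $(x,x+y,x+y^2,\dots,x+y^k)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $q=r^{2k}$ with $r$ a power of $p$. There is a subset of $F_q$ of size $q^{1-\frac1{2k}}$ which contains the progression for exactly $r^{2k-1+m}$ pairs $(x,y)$.
\item Let $q=p^{m(2k/m)^j}$ with $j\geq1$. There is a subset of $F_q$ of size at least $(q/p^m)^{1-\frac1{2k-m}}$ which contains no nontrivial progression.
\end{enumerate}
\end{theorem}

When $k=2$, part (i) gives a set of size $q^{\frac34}$ with only $q$ quadratic progressions, while a random set of that size has about $q^{\frac54}$. The upper bounds quoted above all come from showing that a large set has at least a constant multiple of the random count. Over general finite fields, no argument with that conclusion can go below $\frac34$. Part (ii) beats the random exponent for every even $k$, and it leads to the exponent $1-\frac{1+o(1)}{2k}$ for all large $k$.

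These results do not determine the threshold for $(x,x+y,x+y^2)$. The upper bound $\frac56$ is unchanged, and the existence of a single quadratic progression may still be governed by $\frac23$. The constant $c$ in Theorem \ref{thm:prime} is very small.

The sets in Theorem \ref{thm:prime} come from number fields, for which we fix some notation. For a number field $K$ we write $\mathcal O_K$ for its ring of integers, $\Delta_K$ for the absolute value of its discriminant, and $\Tr$ and $\Nm$ for the trace and norm to $\mathbb Q$. We write $X\lesssim Y$ when $X/Y$ is bounded by an absolute constant. Given a positive integer $Q$ and a finite set $A_0\subset\mathcal O_K$, put
$$
W(A_0):=\{(a_1-a_0)^2-Q(a_2-a_0)\ :\ a_0,a_1,a_2\in A_0,\ a_1\neq a_0\}.
$$
We pass from $\mathcal O_K$ to $F_p$ with the following lemma.

\begin{lemma}\label{lem:transfer}
Suppose that $p\nmid Q$, and that $\pi:\mathcal O_K\to F_p$ is a ring homomorphism with no zero on $W(A_0)$. Then $A=Q^{-1}\pi(A_0)$ has $|A_0|$ elements and contains no nontrivial progression $(x,x+y,x+y^2)$.
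\end{lemma}

\begin{proof}
Taking $a_2=a_0$ shows that $\pi(a_1-a_0)^2\neq0$ whenever $a_1\neq a_0$. Hence $\pi$ is injective on $A_0$. Suppose that $y\neq 0$ and that
$$
Qx=\pi(a_0),\qquad Q(x+y)=\pi(a_1),\qquad Q(x+y^2)=\pi(a_2)
$$
with $a_0,a_1,a_2\in A_0$. Then $a_1\neq a_0$, and
$$
\pi\big((a_1-a_0)^2-Q(a_2-a_0)\big)=Q^2y^2-Q^2y^2=0.
$$
This contradicts the hypothesis.
\end{proof}

\section{Acknowledgments and Use of Artificial Intelligence}
This paper, including its proofs, was produced by an AI model.

The earlier work closest to Theorem \ref{thm:prime} is Pohoata's counterexample for the Elekes--R\'onyai problem \cite{Po1}. The idea of forcing a quadratic polynomial to be a square modulo many split primes is his, and so is the computation leading to \eqref{eq:Wsize}. The use of a fixed trace to exclude squares in a totally real field also comes from Pohoata \cite{Po2}. Towers with prescribed split primes were studied by Hajir, Maire and Ramakrishna \cite{HMR}, and were used in OpenAI's disproof of the unit distance conjecture; see \cite{ABG}. Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} reduced constructions in such towers modulo a prime, and \eqref{eq:boxlower} appears in their paper. The additional difficulty here is that the elements of $W(A_0)$ may have norm larger than $p$, so that reduction can create new progressions. We deal with this by averaging over $p$.

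The case $k=1$ of Theorem \ref{thm:monomial} is the classical independent set in a Paley graph of square order. Looking for progression-free sets among subspaces over a subfield follows Lewko \cite{L}.

\section{Reduction to a family of number fields}

We begin the proof of Theorem \ref{thm:prime} with two lattice point estimates. Let $K$ be totally real of degree $d$, with embeddings $\sigma_1,\dots,\sigma_d$. These identify $\mathcal O_K$ with a lattice of covolume $\Delta_K^{1/2}$ in $\mathbb R^d$. Define
$$
B_K(X):=\{a\in\mathcal O_K:\ |\sigma_i(a)|\leq X\text{ for all }i\}.
$$
By averaging, some translate of $[0,X]^d$ contains at least $X^d\Delta_K^{-1/2}$ lattice points. Subtracting one of them from all of them gives
\begin{equation}\label{eq:boxlower}
|B_K(X)|\geq X^d\Delta_K^{-1/2}.
\end{equation}
A nonzero algebraic integer has a conjugate of absolute value at least $1$. Distinct elements of a residue class modulo $Q\mathcal O_K$ therefore differ by at least $Q$ in some coordinate, so the open cubes of side $Q$ centered at them are disjoint. Comparing volumes, we find that for every $a\in\mathcal O_K$,
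\begin{equation}\label{eq:boxupper}
|B_K(X)\cap(a+Q\mathcal O_K)|\leq\left(\frac{2X}{Q}+1\right)^d.
\end{equation}

The field that we use will depend on $p$. In order to average over $p$, we need all of these fields to belong to one small family. The next proposition supplies it, and its proof is deferred to Section \ref{sec:fields}.

\begin{proposition}\label{prop:fields}
There are constants $D,H\geq1$, an odd squarefree integer $Q$, and, for each power of two $d$, a family $\mathcal K_d$ of totally real fields of degree $d$, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $K\in\mathcal K_d$, then $\Delta_K\leq D^d$ and every prime dividing $Q$ splits completely in $K$.
\item Every prime $p>D$ splits completely in some $K\in\mathcal K_d$.
\item We have $|\mathcal K_d|\leq H^d$.
\item With $\ell$ running over the primes dividing $Q$, we have
$$
\rho:=\prod_{\ell\mid Q}\frac{\ell+1}{2\ell}\leq\frac1{104DH}.
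$$
\end{enumerate}
\end{proposition}

Fix these data. Let $P$ be large, and consider the primes in $(P,2P]$. Put $Y=\max(Q^2,24D)$, and let $d$ be the largest power of two with $P^{1/d}\geq Y$. Then $Y\leq P^{1/d}<Y^2$. In particular $d\lesssim\log P$, and
\begin{equation}\label{eq:kappa}
2^d\geq P^{\kappa},\qquad\text{where}\quad\kappa:=\frac{\log2}{2\log Y}.
\end{equation}
We take
$$
X=2D^{1/2}P^{\frac1{2d}},
$$
so that $Q\leq X\leq2D^{1/2}Y$.

Let $K\in\mathcal K_d$. By (a) and \eqref{eq:boxlower}, the box $B_K(X)$ has at least $2^dP^{1/2}$ elements. Their traces are integers in $[-dX,dX]$. We may therefore fix a subset $A_K\subset B_K(X)$ on which the trace is constant, with
\begin{equation}\label{eq:Asize}
|A_K|\geq\frac{2^dP^{1/2}}{2dX+1}\gtrsim\frac{P^{\frac12+\kappa}}{\log P}.
\end{equation}
This set depends only on $K$ and $P$.

Consider an element $w=(a_1-a_0)^2-Q(a_2-a_0)$ of $W(A_K)$. Since $\Tr(a_2-a_0)=0$ and $K$ is totally real,
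$$
\Tr(w)=\sum_{i=1}^d\sigma_i(a_1-a_0)^2>0.
$$
Thus $w\neq0$. We also have $|\sigma_i(w)|\leq4X^2+2QX\leq6X^2$ for every $i$. Since $24D\leq P^{1/d}$, it follows that
\begin{equation}\label{eq:norm}
1\leq|\Nm(w)|\leq(6X^2)^d=(24D)^dP\leq P^2.
\end{equation}

Next we bound the number of possible $w$. Each of them is a square modulo $Q\mathcal O_K$. By (a) and the Chinese remainder theorem,
$$
\mathcal O_K/Q\mathcal O_K\cong\prod_{\ell\mid Q}F_\ell^{\,d},
$$
and this ring has exactly $(\rho Q)^d$ squares. Applying \eqref{eq:boxupper} to $B_K(6X^2)$, and then using (d), gives
\begin{equation}\label{eq:Wsize}
|W(A_K)|\leq(\rho Q)^d\left(\frac{12X^2}{Q}+1\right)^d\leq(13\rho X^2)^d=(52\rho D)^dP\leq(2H)^{-d}P.
\end{equation}

Call a prime $p\in(P,2P]$ exceptional if it divides $\Nm(w)$ for some $K\in\mathcal K_d$ and some $w\in W(A_K)$. By \eqref{eq:norm}, each such norm has at most one prime factor greater than $P$. By (c), \eqref{eq:Wsize} and \eqref{eq:kappa}, the number of exceptional primes is at most
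$$
H^d(2H)^{-d}P\leq P^{1-\kappa}.
$$

Suppose that $p\in(P,2P]$ is not exceptional. Since $P\geq Y$, we have $p>D$ and $p>Q$. By (b), there is a field $K\in\mathcal K_d$ with a prime ideal $\mathfrak p$ such that $\mathcal O_K/\mathfrak p=F_p$. Every element of $\mathfrak p$ has norm divisible by $p$, so $\mathfrak p$ is disjoint from $W(A_K)$. Lemma \ref{lem:transfer} and \eqref{eq:Asize} now give a progression-free subset of $F_p$, and it has at least $p^{\frac12+\frac\kappa2}$ elements once $P$ is large.

Summing the number of exceptional primes over dyadic ranges, we obtain Theorem \ref{thm:prime} with $c=\kappa/2$, assuming Proposition \ref{prop:fields}.

\section{Proof of Proposition \ref{prop:fields}}\label{sec:fields}

We use two classical results, both of which can be found in Koch's book \cite{K}. The first is due to Shafarevich and Koch \cite[Chapter 11]{K}.

\begin{theorem}\label{thm:koch}
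Let $T$ be a set of $t$ odd primes, and let $\Omega$ be the maximal pro-$2$ extension of $\mathbb Q$ which is unramified outside $T\cup\{\infty\}$. Then $\Gal(\Omega/\mathbb Q)$ has a pro-$2$ presentation with $t$ generators and at most $t$ relations.
\end{theorem}

The second is the Golod--Shafarevich inequality \cite[Chapter 7]{K}.

\begin{theorem}\label{thm:gs}
Let $G$ be a nontrivial finite $2$-group whose minimal number of generators is $g$. Then $\dim H^2(G,F_2)>g^2/4$.
\end{theorem}

Recall that $\dim H^2(G,F_2)$ is at most the number of relations in any pro-$2$ presentation of $G$, whether or not the presentation is minimal. This follows from the inflation-restriction sequence.

\begin{proof}[Proof of Proposition \ref{prop:fields}]
Let $t$ be a large integer, and let $T$ consist of the first $t$ primes congruent to $1$ modulo $4$. Put
$$
D=\prod_{\ell\in T}\ell,\qquad H=2^t,\qquad s=\lfloor t^2/5\rfloor.
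$$
By the prime number theorem in arithmetic progressions, $\log D\lesssim t\log t$. Let $\Omega$ be as in Theorem \ref{thm:koch}, and let $G=\Gal(\Omega/\mathbb Q)$. The field
$$
E=\mathbb Q(\sqrt\ell:\ell\in T)
$$
is totally real, has degree $2^t$, and lies in $\Omega$.

Choose a set $S$ of $s$ primes congruent to $1$ modulo $D$, and let $Q$ be their product. By quadratic reciprocity, these primes split completely in $E$. Define $\mathcal K_d$ to be the family of all totally real subfields of $\Omega$ of degree $d$ in which every prime of $S$ splits completely.

We first check (a). A field $K\in\mathcal K_d$ ramifies only at primes $\ell\in T$. Its ramification indices are powers of two, so the ramification is tame. Writing $e$ and $f$ for ramification indices and residue degrees, the exponent of $\ell$ in $\Delta_K$ is
$$
\sum_{\mathfrak l\mid\ell}f_{\mathfrak l}(e_{\mathfrak l}-1)\leq d.
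$$
Hence $\Delta_K\leq D^d$. The splitting condition holds by definition.

For (b), let $p>D$, so that $p$ is unramified in $\Omega$. Let $G_p$ be the quotient of $G$ by the closed normal subgroup generated by a complex conjugation and by one Frobenius element for each prime in $S\cup\{p\}$. Let $\Omega_p\subset\Omega$ be the corresponding field. It is totally real, and every prime in $S\cup\{p\}$ splits completely in it. By Theorem \ref{thm:koch},
$$
\dim H^2(G_p,F_2)\leq t+s+2.
$$
Among the elements that we have killed, only the Frobenius at $p$ can act nontrivially on $E$. Therefore $G_p$ surjects onto $(\mathbb Z/2\mathbb Z)^{t-1}$, and it needs at least $t-1$ generators. For all large $t$, independently of $p$, we have
$$
t+s+2\leq\frac{(t-1)^2}{4}.
$$
Theorem \ref{thm:gs} then shows that $G_p$ is infinite. An infinite pro-$2$ group has an open subgroup of index $d$ for every power of two $d$. The subfield of $\Omega_p$ fixed by such a subgroup belongs to $\mathcal K_d$, and $p$ splits completely in it.

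For (c), it suffices to count the open subgroups of index $d=2^j$ in $G$. Each of them is the last term of a chain
$$
G=U_0\supset U_1\supset\dots\supset U_j
$$
of open subgroups with $[U_i:U_{i+1}]=2$. By Schreier's bound, $U_i$ is topologically generated by at most $t2^i$ elements. Given $U_i$, there are thus at most $2^{t2^i}$ choices for $U_{i+1}$. Consequently
$$
|\mathcal K_d|\leq\prod_{i=0}^{j-1}2^{t2^i}\leq2^{td}=H^d.
$$

Finally, $\rho\leq(2/3)^s$, while $\log(104DH)\lesssim t\log t$. Since $s$ grows quadratically in $t$, property (d) holds once $t$ is large. We fix such a $t$.
\end{proof}

\section{Constructions in extension fields}

Both of the remaining constructions are hyperplanes over a subfield. Membership of the powers of an element in the hyperplane is a condition on the power sums of its conjugates. Given $u_1,\dots,u_n$, write $s_j=\sum_iu_i^j$, and let $e_j$ be the elementary symmetric polynomials, with $e_0=1$. Newton's identities state that
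\begin{equation}\label{eq:newton}
je_j=\sum_{i=1}^j(-1)^{i-1}e_{j-i}s_i,\qquad1\leq j\leq n.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:monomial}]
Let
$$
V=\{x\in F_q:\ \Tr_{F_q/F_r}(x)=0\}.
$$
Then $|V|=r^{2k-1}=q^{1-\frac1{2k}}$. Suppose that $V$ contains the progression with some $y\neq0$, and put $u=y^{2k}$. Taking differences, we see that $u,u^3,\dots,u^{2k-1}$ lie in $V$.

Apply \eqref{eq:newton} to the $2k$ elements $u^{r^i}$, $0\leq i<2k$. We know that $s_j=0$ for all odd $j<2k$. If $j$ is odd, then in each term of \eqref{eq:newton} either $i$ or $j-i$ is odd. Since $p>2k$, induction gives $e_j=0$ for all odd $j$. Hence
$$
\prod_{i=0}^{2k-1}\big(Z-u^{r^i}\big)
$$
is an even polynomial, and $-u$ is one of its roots. So, for some $i$,
\begin{equation}\label{eq:minus}
u^{r^i-1}=-1.
\end{equation}

On the other hand, the multiplicative order of $y^{r-1}$ divides
$$
M=\frac{r^{2k}-1}{r-1}.
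$$
Write $2k=2^am$ with $m$ odd. Then
$$
M=(1+r+\dots+r^{m-1})\prod_{j=0}^{a-1}\big(r^{2^jm}+1\big).
$$
The first factor is odd. Since $r\equiv1\pmod4$, each of the other factors is congruent to $2$ modulo $4$. Thus $M/2^a$ is odd, and $u^{r-1}=(y^{r-1})^{2k}$ has odd order. The left side of \eqref{eq:minus} is a power of $u^{r-1}$, whereas $-1$ has order two. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:consecutive}]
Let $q=r^{2k}$, and this time put
$$
V=\{x\in F_q:\ \Tr_{F_q/F_{r^2}}(x)\in F_r\}.
$$
The trace is surjective, so $V$ is an additive subgroup of size $r^{2k-1}$. We claim that
\begin{equation}\label{eq:residual}
\{y\in F_q:\ y,y^2,\dots,y^k\in V\}=F_{r^m}.
\end{equation}

If $x\in F_{r^m}$, then $\Tr_{F_q/F_{r^2}}(x)$ is a sum of powers of $x$. It therefore lies in $F_{r^m}\cap F_{r^2}$, which equals $F_r$ because $m$ is odd. Thus $F_{r^m}\subset V$, and this gives one inclusion.

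Conversely, suppose that $y,\dots,y^k\in V$. The first $k$ power sums of the elements $y^{r^{2i}}$, $0\leq i<k$, then lie in $F_r$. Since $p>k$, it follows from \eqref{eq:newton} that
$$
\prod_{i=0}^{k-1}\big(Z-y^{r^{2i}}\big)\in F_r[Z].
$$
As $y$ is a root, so is $y^r$. Hence $y^r=y^{r^{2i}}$ for some $i$, and $y$ is fixed by an odd power of the automorphism $x\mapsto x^r$. The degree of $y$ over $F_r$ is therefore an odd divisor of $2k$. So $y\in F_{r^m}$, which proves \eqref{eq:residual}.

A pair $(x,y)$ gives a progression in $V$ exactly when $x\in V$ and $y$ belongs to the set in \eqref{eq:residual}. This proves (i).

For (ii), let $R(q)$ be the largest size of a subset of $F_q$ with no nontrivial progression. Take such a subset of $F_{r^m}$, and place one translate of it in each coset of $F_{r^m}$ in $V$. By \eqref{eq:residual}, every progression in $V$ lies in a single coset. The union of the translates is therefore progression-free, and
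$$
R(r^{2k})\geq r^{2k-1-m}R(r^m)=\left(\frac{r^{2k}}{r^m}\right)^{1-\frac1{2k-m}}R(r^m).
$$
Apply this with $r=p^{(2k/m)^i}$ for $i=0,\dots,j-1$. The factors telescope, and $R(p^m)\geq1$, so we obtain (ii).
\end{proof}

A set which avoids the progression with $k'$ powers also avoids it with $k\geq k'$ powers. For large $k$, choose a power of two in $(\sqrt k/2,\sqrt k]$, and let $k'$ be its largest multiple not exceeding $k$. Then $k'>k-\sqrt k$, and the odd part of $k'$ is less than $2\sqrt k$. Part (ii) for $k'$ gives an exponent of at least
$$
1-\frac1{2k-4\sqrt k},
$$
as claimed in the introduction.

\section{Upper bounds and questions}\label{sec:upper}

We finish by showing that the exponent in Theorem \ref{thm:monomial} is the best that subgroups can give. This is a standard consequence of Weil's bound. It states that if $e(\cdot)$ is a nontrivial additive character and $f\in F_q[y]$ has degree $n$ with $1\leq n<p$, then
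$$
\Big|\sum_{y\in F_q}e(f(y))\Big|\leq(n-1)q^{1/2};
$$
see \cite[Theorem 5.38]{LN}.

\begin{proposition}\label{prop:weil}
Let $P_1,\dots,P_k\in F_q[y]$ be linearly independent, vanish at $0$, and have degree at most $n<p$. If $A\subset F_q$ and $|A|\geq n^{1/k}q^{1-\frac1{2k}}$, then there is a $y\neq0$ with $P_1(y),\dots,P_k(y)\in A-A$.
\end{proposition}

\begin{proof}
Let $|A|=\alpha q$, and put $\widehat{1_A}(\xi)=q^{-1}\sum_{x\in A}e(-x\xi)$. The function
$$
g(z):=\frac{|A\cap(A-z)|}{q}=\sum_{\xi\in F_q}|\widehat{1_A}(\xi)|^2e(\xi z)
$$
is supported on $A-A$. Its coefficients sum to $\alpha$, and the one at $\xi=0$ is $\alpha^2$. Every nontrivial linear combination of the $P_j$ is nonconstant. Expanding the product, applying Weil's bound, and removing the term $y=0$, we get
$$
\frac1q\sum_{y\neq0}\prod_{j=1}^kg(P_j(y))\geq\alpha^{2k}-(n-1)q^{-1/2}\alpha^k-\frac{\alpha^k}{q}.
$$
This is positive, because $\alpha^k\geq nq^{-1/2}$.
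\end{proof}

The monomials in Theorem \ref{thm:monomial} have degree less than $4k^2\leq4^k$. In the fields of that theorem with $p>4k^2$, the largest set whose difference set contains no tuple $(P_1(y),\dots,P_k(y))$ with $y\neq0$ therefore has size between $q^{1-\frac1{2k}}$ and $4q^{1-\frac1{2k}}$. The same is true of the largest progression-free subgroup.

The quadratic progression behaves differently. Suppose that $V$ is an additive subgroup with $|V|>q^{\frac23}$. Over $F_p$ we then have $\dim V>2\operatorname{codim}V$, and the condition $y^2\in V$ is a system of $\operatorname{codim}V$ homogeneous quadratic equations for $y\in V$. By Chevalley's theorem, homogeneous equations over a finite field have a nonzero common solution when the number of variables exceeds the sum of their degrees. So Lewko's example is optimal among subgroups, even though the count of progressions already fails at $\frac34$.

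We do not know whether an arbitrary set of size $Cq^{\frac34}$ must contain about the random number of quadratic progressions. We also do not know whether Theorem \ref{thm:prime} holds for every large prime.

\begin{thebibliography}{99}

\bibitem{ABG} N. Alon, T. F. Bloom, W. T. Gowers, D. Litt, W. Sawin, A. Shankar, J. Tsimerman, V. Wang and M. M. Wood, \emph{Remarks on the disproof of the unit distance conjecture}, arXiv:2605.20695.

\bibitem{BSSZ} T. F. Bloom, W. Sawin, C. Schildkraut and D. Zhelezov, \emph{The sum-product conjecture is false for real numbers}, arXiv:2605.28781.

\bibitem{BC} J. Bourgain and M.-C. Chang, \emph{Nonlinear Roth type theorems in finite fields}, Israel J. Math. \textbf{221} (2017), 853--867.

\bibitem{DLS} D. Dong, X. Li and W. Sawin, \emph{Improved estimates for polynomial Roth type theorems in finite fields}, J. Anal. Math. \textbf{141} (2020), 689--705.

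\bibitem{HMR} F. Hajir, C. Maire and R. Ramakrishna, \emph{Cutting towers of number fields}, Ann. Math. Qu\'e. \textbf{45} (2021), 321--345.

\bibitem{KW} N. Kavrut and S. Wu, \emph{A bilinear estimate in $\mathbb F_p$}, preprint, 2024.

\bibitem{K} H. Koch, \emph{Galois Theory of $p$-Extensions}, Springer, Berlin, 2002.

\bibitem{L} M. Lewko, \emph{An improved non-linear Roth-type theorem in finite fields}, arXiv:2604.27501.

\bibitem{LN} R. Lidl and H. Niederreiter, \emph{Finite Fields}, 2nd ed., Cambridge University Press, 1997.

\bibitem{P1} S. Peluse, \emph{Three-term polynomial progressions in subsets of finite fields}, Israel J. Math. \textbf{228} (2018), 379--405.

\bibitem{P2} S. Peluse, \emph{On the polynomial Szemer\'edi theorem in finite fields}, Duke Math. J. \textbf{168} (2019), 749--774.

\bibitem{Po1} C. Pohoata, \emph{Split primes and the Elekes--R\'onyai problem}, arXiv:2606.13619.

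\bibitem{Po2} C. Pohoata, \emph{The sharp exponent for the minimal distance problem}, preprint, 2026.

\bibitem{Y} K. Younis, \emph{Lower bounds in the polynomial Szemer\'edi theorem}, arXiv:1908.06058.

\end{thebibliography}

\end{document}
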